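\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{Remark}[Theorem]{Remark}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\I}{\mathrm i}
\newcommand{\E}{\mathrm e}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sgn}{sgn}

\title{How the Periodically Driven Toda Lattice\\ Settles into a Periodic Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the semi-infinite Toda lattice, driven at its end with a subcritical mean velocity and a small periodic modulation, becomes time periodic at every site. This behavior was observed numerically by Deift, Kriecherbauer, and Venakides in 1995. The result holds for all driving frequencies except the thresholds, hence for any number of radiated phases, and for finite energy initial data of any size. The proof turns the $g$-function of the shock problem into a Lyapunov functional for the boundary value problem.
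\end{abstract}

\section{Introduction}

The driven Toda lattice is a semi-infinite chain of particles with exponential nearest neighbor forces whose end particle is moved by a piston. We study the motion which remains behind the wave front when the velocity of the piston is periodic. The equations are
\begin{gather}
\ddot x_n=\E^{x_{n-1}-x_n}-\E^{x_n-x_{n+1}},\qquad n\geq1,\quad t\geq0,\label{toda}\\
x_0(t)=vt+h(t),\qquad h(t)=\sum_{j\in\Z}h_j\E^{\I j\gamma t},\label{driver}
\end{gather}
where $h$ is a given real function of period $T=2\pi/\gamma$. The initial data are assumed to have finite energy,
\begin{gather}\label{data}
\sum_{n\geq1}\dot x_n(0)^2+\sum_{n\geq0}\big(x_n(0)-x_{n+1}(0)\big)^2\leq K.
\end{gather}
The classical case is a lattice which is initially at rest.

For $h=0$, a reflection in the piston turns \eqref{toda}, \eqref{driver} into an initial value problem on $\Z$ with steplike data. This is the Toda shock problem \cite{hfm}, and inverse scattering applies to it. It was solved by Venakides, Deift, and Oba \cite{vdo} for supercritical velocities $v>2$, by Kamvissis \cite{kam} for $0<v<2$, and by Deift, Kamvissis, Kriecherbauer, and Zhou \cite{dkkz} for $v<0$. Egorova and Michor \cite{em} obtained precise asymptotics behind the shock, including the effect of eigenvalues and resonances.

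For nonconstant $h$ the reflection is lost. The spectrum of the Lax matrix moves, at a rate which depends on the unknown force on the piston \cite{kaup}. Deift, Kriecherbauer, and Venakides \cite{dkv} studied this problem at subcritical velocities. Their experiments showed that the lattice settles into a motion with the period of the driver. This motion consists of a boundary layer and a multiphase wave, and the number of phases changes when $\gamma$ crosses one of a sequence of thresholds. They constructed periodic solutions of this type for small $h$, and they analysed the limiting spectrum on the basis of an ansatz. Convergence of the solution to a periodic state was left open. The long-time behavior of periodically forced integrable systems also appears in Deift's lists of open problems \cite{d1,d2}.

To our knowledge, convergence has not been proved for any nonconstant $h$. The corresponding results for the nonlinear Schr\"odinger equation in \cite{lf} cover finitely many orders of perturbation theory, and the recent constructions of the Toda flow for general data \cite{kxz,zh} concern the unforced lattice.

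In this paper we prove the convergence for small $h$. In particular, we allow
\begin{itemize}\itemsep=0pt
\item any subcritical mean velocity, compressing or rarefying,
\item any frequency other than a threshold, and so any number of radiated phases,
\item initial data of any size, with no condition on eigenvalues or resonances.
\end{itemize}

Our starting point is the method of \cite{em}. There the phase function is replaced by a $g$-function (cf.~\cite{dvz}), which is the normalized Abel integral in the exponent of a Baker--Akhiezer function. The solution is divided by this exponent, the signature of $\re g$ decides which spectral data matter, and the eigenvalues in the gap enter through an explicit term. We carry this out along the time axis at the piston. No Riemann--Hilbert problem with known jumps is available, so we integrate the logarithm of the quotient against a second normalized Abel differential. The result is bounded below, because every eigenvalue in a gap contributes with a favorable sign. Its time derivative is essentially minus the square of the error in the force. As in \cite{em}, no local parametrices are needed.

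Before stating the theorem we fix some notation. Put
\begin{gather}\label{param}
a=1+\frac v2,\qquad \ell=\Big\lfloor\frac{2a}{\gamma}\Big\rfloor,\qquad
\eps=\sum_{j\in\Z}\big(1+j^2\gamma^2\big)|h_j|.
\end{gather}
Behind an unmodulated piston the force between neighbors is $a^2$, and the largest frequency of small oscillations is $2a$. Thus $\ell$ is the number of harmonics of the driver which can propagate.

\begin{Theorem}\label{main}
Let $-2<v<2$, $K>0$, and let $\gamma>0$ satisfy $2a/\gamma\notin\N$. There exists $\eps_0=\eps_0(v,\gamma,K)>0$ with the following property. If $\eps\leq\eps_0$, then \eqref{toda}, \eqref{driver} has a solution $\hat x$ such that all $\hat x_n(t)-vt$ are $T$-periodic, and every solution $x$ with initial data \eqref{data} satisfies, for every $n\geq1$,
\begin{gather}
x_n(t)-\hat x_n(t)\to0,\qquad \dot x_n(t)-\dot{\hat x}_n(t)\to0\qquad\text{as}\quad t\to\infty,\label{conv}\\
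\int_0^\infty\Big(|x_n-\hat x_n|^2+\big|\dot x_n-\dot{\hat x}_n\big|^2\Big)\,dt<\infty.\label{l2}
\end{gather}
The Lax matrix of $\hat x$ is bounded. Its essential spectrum, which is also the essential support of its absolutely continuous spectrum, is
\begin{gather}\label{Sigma}
\Sigma=[-2,E_0]\setminus\bigcup_{j=1}^{\ell}\big(E_j^-,E_j^+\big),
\end{gather}
where some gaps may be closed, $E_0\to2+2v$ and $E_j^\pm\to v+\sqrt{4a^2-j^2\gamma^2}$ as $\eps\to0$.
\end{Theorem}

\begin{Remark}
$(i)$ By Remling's Denisov--Rakhmanov theorem \cite{rem}, a half-line Jacobi matrix with these spectral properties approaches the isospectral torus of $\Sigma$ as $n\to\infty$. Hence $\hat x$ is a finite gap wave with at most $\ell$ phases plus a boundary layer, as predicted in \cite{dkv}. For $\gamma>2a$ only the boundary layer remains.

$(ii)$ The limit does not depend on the initial data. The limiting force on the piston is computed by a convergent iteration in Lemma~\ref{model}. To first order,
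\[
\E^{\hat x_0-\hat x_1}=a^2-a\sum_{j}\I j\gamma\,k_jh_j\E^{\I j\gamma t}+O\big(\eps^2\big),
\]
with $k_j$ given by \eqref{kj}.

$(iii)$ We do not treat large $h$, the thresholds $\gamma=2a/j$, or velocities $|v|\geq2$. For $v>2$ the lattice oscillates with a frequency of its own already when $h=0$ \cite{vdo}, so the conclusion fails there.

$(iv)$ Besides \cite{em}, we borrow the following ideas. The motion of the spectrum under forcing is taken from \cite{kaup,dkv}. Lemma~\ref{lower} is modelled on the sum rules of \cite{dk,ks} and their finite gap versions \cite{dks,yud}, and one step in it is a form of Carmona's formula \cite{car}. The use of the maximum principle in Lemma~\ref{observe} is a classical device of Carleman and Levinson.
\end{Remark}

\section{Notations and the Riccati equation at the piston}\label{sec2}

Throughout, $C_0$ and $C_1$ denote constants which depend only on $v$, $\gamma$, $K$; the value of $C_0$ may increase from line to line. In Section~\ref{sec3} a further parameter $B$ is introduced. The constants $C$, $c$ and those in $O(\cdot)$ may also depend on $B$, but not on $h$, on time, or on the initial data. The symbol $o(1)$ refers to $\eps\to0$ with $B$ fixed. All statements are made for $\eps$ below a threshold depending on $v$, $\gamma$, $K$, $B$.

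We first collect the facts about the Lax matrix which we need (cf.~\cite{dkv,tes}).
\begin{itemize}
\item \emph{The Flaschka variables} $p_n=\dot x_n$ and $a_n=\E^{(x_n-x_{n+1})/2}$ satisfy
\begin{gather}\label{flaschka}
\dot p_n=a_{n-1}^2-a_n^2,\quad n\geq1,\qquad \dot a_n=\tfrac12a_n(p_n-p_{n+1}),\quad n\geq0.
\end{gather}
We solve this system in $\ell^\infty$. The velocity $p_0=v+\dot h$ is given, with $|\dot h|,|\ddot h|\leq\eps\leq1$. The force $F=a_0^2$ is unknown.

\item \emph{The Lax matrix} $J(t)$ on $\ell^2(\N)$ has diagonal $p_1,p_2,\dots$ and off-diagonal $a_1,a_2,\dots$. It satisfies
\begin{gather}\label{lax}
\dot J=[\mathcal B,J]+F\langle e_1,\cdot\,\rangle e_1,
\end{gather}
where $\mathcal B$ is skew-symmetric with $\mathcal B_{n+1,n}=a_n/2$ and no other entries below the diagonal. Hence $J(t)$ is unitarily equivalent to $J(0)$ plus a nonnegative trace class operator. In particular, $\inf\spec J(t)\geq\inf\spec J(0)$.

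\item \emph{The Weyl function} is used in the two forms
\[
M(z,t)=F\big\langle e_1,(z-J)^{-1}e_1\big\rangle,\qquad N(z,t)=z-p_0-2M(z,t).
\]
We have $\im N\geq\im z$ in the upper half plane $\C_+$, and $N=z-p_0-2F/z+O(z^{-2})$ at infinity. By \eqref{lax}, $\dot M=M^2-(z-p_0)M+F$, that is,
\begin{gather}\label{riccati}
\dot N=-\tfrac12N^2+2V,\qquad V=\tfrac14(z-p_0)^2-\tfrac12\dot p_0-F.
\end{gather}

\item \emph{The linear equation} associated with \eqref{riccati} is $\ddot\chi=V\chi$. One solution is
\[
\psi(z,t)=\exp\Big(\frac12\int_0^tN(z,s)\,ds\Big).
\]
Every solution $\chi$ satisfies
\begin{gather}\label{mono}
\frac{d}{dt}\im\big(2\bar\chi\dot\chi\big)=\im z\,(\re z-p_0)\,|\chi|^2.
\end{gather}

\item \emph{The Killip--Simon sum rule} \cite{ks} states that, if $\rho$ is the spectral measure of $J(0)$ and $\la_i$ are its eigenvalues outside $[-2,2]$, then
\begin{multline*}
\frac1{4\pi}\int_{-2}^2\sqrt{4-\la^2}\,\log\frac{\sqrt{4-\la^2}}{2\pi\rho'(\la)}\,d\la+\frac12\sum_i\int_2^{|\la_i|}\sqrt{s^2-4}\,ds\\
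=\sum_{n\geq1}\Big(\frac{p_n^2}4+\frac{a_n^2-1-\log a_n^2}2\Big)\Big|_{t=0},
\end{multline*}
and the first term on the left is nonnegative. Since $\im N(\la+\I0,0)=2\pi F(0)\rho'(\la)$, condition \eqref{data} gives
\begin{gather}\label{ks}
\int_{-2}^2\sqrt{4-\la^2}\,\log^-\im N(\la+\I0,0)\,d\la+\sum_i(|\la_i|-2)^{3/2}\leq C_0.
\end{gather}
\end{itemize}

To measure the size of the solution we reflect it in the piston. Let $\tilde J$ be the Jacobi matrix on $\Z$ with entries $\tilde p_{\pm n}=\pm(p_n-p_0)$ and $\tilde a_n=\tilde a_{-n-1}=a_n$, $n\geq0$. Put $b(t)=\|\tilde J(t)\|$. Then
\begin{gather}\label{bnorm}
\max\big(\|J-p_0\|,\sqrt F\big)\leq b\leq\|J-p_0\|+2\sqrt F.
\end{gather}

\begin{Lemma}\label{apriori}
The solution exists for all $t\geq0$, and $|b(t)-b(s)|\leq\eps|t-s|$. Moreover, suppose that $\int_0^t(F-\hat F)^2\,ds\leq A$ for some function $0\leq\hat F\leq a^2+1$. Then $b(t)$ is bounded by a constant depending only on $A$ and $K$.
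\end{Lemma}

\begin{proof}
By \eqref{flaschka}, $\tilde J$ satisfies the Lax equation on $\Z$ with the additional term $-\ddot h\,\mathrm{diag}(\sgn n)$. This gives the Lipschitz bound, and with it global existence.

Next, $\dot F=F(p_0-p_1)\leq C_0F$, because $p_1\geq\inf\spec J(0)$. For $1\leq s\leq t$ we therefore have
\[
F(s)\leq\E^{C_0}\min_{[s-1,s]}F\leq\E^{C_0}\big(a^2+1+\sqrt A\big),
\]
and $F(s)\leq\E^{C_0}F(0)$ for $s\leq1$. Choose $\la_*>4+\max_{[0,t]}F$, depending only on $A$ and $K$, such that $\la_*>\|J(0)\|$ and $0<M(\la,0)<1$ for $\la\geq\la_*$. For such $\la$ the Riccati equation gives $\dot M>0$ at $M=0$ and $\dot M<0$ at $M=1$. Its solution thus stays in $(0,1)$, and $M(\cdot,t)$ is real analytic on $(\la_*,\infty)$. Hence $\sup\spec J(t)\leq\la_*$, and \eqref{bnorm} applies.
\end{proof}

\section{$g$-function and its connection with the Floquet solutions}\label{sec3}

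In this section we construct the limiting force $\hat F$ and the objects attached to it. Introduce the variables
\[
\zeta=z-v=a\big(k+k^{-1}\big),\qquad S=a\big(k^{-1}-k\big).
\]
When $S$ is regarded as a function of $z$ we take $|k|<1$. Then $S=\sqrt{\zeta^2-4a^2}\sim\zeta$, with the cut $[-2,2+2v]$. It solves \eqref{riccati} for $h=0$, $F=a^2$. Set
\[
c_j=\sqrt{4a^2-j^2\gamma^2}>0,\quad |j|\leq\ell,\qquad \eta=\tfrac14\min(c_\ell,2-v),
\]
and let $Q_\pm=\{z\in\C_+\colon\pm\re\zeta>\eta\}$. For $\eps<\eta$, the right hand side of \eqref{mono} has a fixed sign in each of these quadrants.

Let $B\geq1$ be a parameter, to be fixed in Section~\ref{sec5}. We use the confocal ellipses
\[
\Gamma_s=\{z\colon\zeta=R\cosh(s+\I\phi),\ \phi\in\R\},\qquad R=100(B+a+1),
\]
oriented counterclockwise. Choose $\sigma>0$ with $R\sinh2\sigma<\sqrt{(\ell+1)^2\gamma^2-4a^2}$, and let $\mathcal E$ be the interior of $\Gamma_{2\sigma}$. Let $\D_0,\dots,\D_\ell$ be closed discs centered at $v+c_0,\dots,v+c_\ell$. Their radius is less than $\eta$, and so small that the discs of double radius are disjoint and lie inside $\Gamma_{\sigma/4}$. Finally, put
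\[
\mathcal U=\big\{k\colon |k|<1\ \text{or}\ z(k)\in\mathcal E\big\}\setminus\big\{k\colon z(k)\in\D_0\cup\dots\cup\D_\ell\big\}.
\]

The $j$th harmonic is resonant at the zeros of
\begin{gather}\label{factor}
\I j\gamma+S=-\frac ak\,(k-k_j)\big(k+k_j^{-1}\big),
\end{gather}
where
\begin{gather}\label{kj}
k_j=\frac{-c_j+\I j\gamma}{2a},\quad|j|\leq\ell,\qquad
k_j=\frac{\I\big(j\gamma-\sgn(j)\sqrt{j^2\gamma^2-4a^2}\big)}{2a},\quad|j|>\ell.
\end{gather}
The domain $\mathcal U$ is bounded and contains exactly one zero of each pair. Indeed, the points $k_j$ lie in a compact subset of $\mathcal U$, while $|k+k_j^{-1}|\geq c(1+|j|)$ on $\mathcal U$. This leaves one condition for each Fourier coefficient of $\hat F$.

\begin{Lemma}\label{model}
There exist a real continuous $T$-periodic function $\hat F=a^2+O(\eps)$ and a $T$-periodic solution $\hat N(k,t)$ of \eqref{riccati} with $F=\hat F$, holomorphic in $k\in\mathcal U\setminus\{0\}$, such that $\hat N(\bar k,t)=\overline{\hat N(k,t)}$ and
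\begin{gather}\label{modelest}
\hat N=S+O(\eps)\quad\text{uniformly},\qquad \hat N=z-p_0-2\hat F/z+O\big(z^{-2}\big)\quad\text{as}\quad k\to0.
\end{gather}
\end{Lemma}

\begin{proof}
With $\hat N=S-\dot h-2m$ and $\hat F=a^2+\varphi$, equation \eqref{riccati} becomes
\begin{gather}\label{meq}
\dot m+Sm=G+\varphi,\qquad G=m^2+\dot h\,(ak+m).
\end{gather}
Consider the Banach algebra of series $m=\sum_jm_j(k)\E^{\I j\gamma t}$ with $m_j$ holomorphic in $\mathcal U$ and norm $\sum_j\sup_{\mathcal U}|m_j|$. We solve \eqref{meq} by requiring
\begin{gather}\label{fixed}
\varphi_j=-G_j(k_j),\qquad
m_j(k)=-\frac{k}{a\big(k+k_j^{-1}\big)}\,\frac{G_j(k)-G_j(k_j)}{k-k_j},
\end{gather}
compare \eqref{factor}. By the maximum principle, the right hand side of the second equation is bounded by $C(1+|j|)^{-1}\sup_{\mathcal U}|G_j|$. Hence it defines a contraction on a ball of radius $O(\eps)$. The fixed point is $C^1$ in $t$. It has the stated symmetry, and $\varphi$ is real, because $\bar k_j=k_{-j}$. Finally, $m$ and $\dot m$ are $O(k)$ at $k=0$, so \eqref{meq} gives $m=\varphi/z+O(z^{-2})$.
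\end{proof}

For $|k|<1$ we denote the values on the two sheets by
\[
N_+(z,t)=\hat N(k,t),\qquad N_-(z,t)=\hat N\big(k^{-1},t\big),\qquad D=N_+-N_-.
\]
Outside the discs, $N_+$ is defined for all $z\notin[-2,2+2v]$, and $N_-$ for those in $\mathcal E$. We have $N_\pm=\pm S+O(\eps)$ there. The \emph{$g$-function} of the problem is
\begin{gather}\label{gdef}
g(z)=\frac1{2T}\int_0^TN_+(z,t)\,dt.
\end{gather}
Let $\mathcal T(z,t)$ be the monodromy matrix over $[t,t+T]$ of the equation $\ddot\chi=V\chi$ with $F=\hat F$, and let $\Delta(z)$ be its trace. Both are entire in $z$. As $\eps\to0$ they converge locally uniformly to their values for $h=0$; in particular, $\Delta^2-4\to4\sinh^2(TS/2)$.

\begin{Lemma}\label{floquet}
The following properties hold.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $N_+$ extends holomorphically to $\C_+$, with $\im N_+>0$. The function $N_-$ extends to $(\mathcal E\cap\C_+)\cup Q_+$, with $\im N_-<0$, and its mean over a period is $-2g$.
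\item[$(b)$] $\Delta^2-4$ has one zero $E_0$ in $\D_0$ and two zeros $E_j^-\leq E_j^+$ in $\D_j$, $j\geq1$. They are real and tend to the centers of the discs as $\eps\to0$. We define $\Sigma$ by \eqref{Sigma}.
\item[$(c)$] $g$ is continuous in $\overline{\C_+}$, and $\re g=0$ on $\Sigma$. The function $\im g$ is constant on each gap $(E_j^-,E_j^+)$ and vanishes on $\R\setminus[-2,E_0]$.
\item[$(d)$] The boundary values from $\C_+$ satisfy $N_-=\overline{N_+}$ a.e.\ on $\Sigma$, and
\[
\int_\Sigma\log^-\im N_+(\la,0)\,d\la\leq C_0.
\]
\item[$(e)$] Let $P(z)=(z+2)(z-E_0)\prod_{j=1}^\ell(z-E_j^-)(z-E_j^+)$, and let $\sqrt P\sim z^{\ell+1}$ have its cuts on $\Sigma$. Then $\sqrt P/D$ extends holomorphically to $\mathcal E$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ Let $z\in Q_\pm$, and let $\chi$ be a Floquet solution with multiplier $\omega$. By \eqref{mono}, the function $\im(2\bar\chi\dot\chi)$ is strictly monotone in $t$. It is multiplied by $|\omega|^2$ over a period. Hence $|\omega|\neq1$, and this function never vanishes. Its signs are opposite for the two multipliers. So \eqref{riccati} has exactly two periodic solutions $2\dot\chi/\chi$. They are holomorphic in $Q_\pm$, and their imaginary parts have opposite signs.

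In the half strip $|\re\zeta|\leq2\eta$, $\im z>0$ we have $\im S\geq c$. Thus $\pm\im N_\pm>0$ there, wherever these functions are defined. This identifies $N_\pm$ with the two periodic solutions on the overlaps and gives the extensions. Finally, $\dot D=-\frac12(N_++N_-)D$ and $\im D>0$, so $N_++N_-$ has mean zero.

$(b)$ The zeros are counted by Hurwitz's theorem, and the count is the same in the doubled discs. They are real because $|\omega|\neq1$ in $Q_+$.

$(c)$ The function $\E^{Tg}$ is a multiplier, so $g$ is continuous in $\overline{\C_+}$. Consider real $\la$ outside the discs. On $(-2,2+2v)$ we have $k^{-1}=\bar k$, hence $N_-=\overline{N_+}$ and $\re g=0$. On the rest of the real line $k$, $N_+$ and $g$ are real. Inside the discs, the count of zeros shows that $\Delta^2\leq4$ on $\Sigma$ and $\Delta^2>4$ off $\Sigma$. So the multipliers are unimodular on $\Sigma$ and real off $\Sigma$, which proves $(c)$.

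$(d)$ Where $\Delta^2<4$ the Floquet solutions are complex conjugate, so $N_-=\overline{N_+}$. The first row of the eigenvector equation for $\mathcal T$ reads
\begin{gather}\label{T12}
\mathcal T_{11}+\tfrac12\mathcal T_{12}N_\pm=\E^{\pm Tg},\qquad\text{whence}\qquad D^2\,\mathcal T_{12}^2=4\big(\Delta^2-4\big).
\end{gather}
On $\Sigma$ this gives $\im N_+=|D|/2\geq C_0^{-1}|\Delta^2-4|^{1/2}$. Since $\Delta^2-4$ converges to a nonzero entire function, the integral of $\log^-|\Delta^2-4|$ over $\Sigma$ is bounded uniformly.

$(e)$ Both $D$ and $S$ are odd under $k\mapsto k^{-1}$. Hence $D/S$ is a holomorphic function of $z$ in $\mathcal E\setminus\bigcup\D_j$. It equals $2+O(\eps)$; near $z=-2$ this follows from the maximum principle. Since $\sqrt P/S$ is also holomorphic there, so is $\sqrt P/D$. In each doubled disc, $(\Delta^2-4)/P$ is holomorphic and has no zeros. By \eqref{T12}, on the annulus around $\D_j$ the function $\sqrt P/D$ is $\mathcal T_{12}/2$ times a branch of $\sqrt{P/(\Delta^2-4)}$. This expression extends to $\D_j$.
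\end{proof}

By $(c)$, $dg$ is a polynomial multiple of $dz/\sqrt P$ whose integrals over the gaps vanish. Thus $g$ is the normalized Abel integral of the second kind for $\Sigma$, as is the $g$-function of \cite{em} on the ray $n/t=0$. Note that all the gaps lie to the right of $v+2\eta$, where the right hand side of \eqref{mono} is positive for $z\in\C_+$.

We now introduce a second differential $\Theta\,dz$. We need a real polynomial of the form
\begin{gather}\label{weight}
w=e\big(\zeta^2\big)-\zeta=q(\zeta)\prod_{j=1}^\ell(\zeta-c_j)^2,\qquad q>0\ \text{on}\ \R.
\end{gather}
For $\ell=0$ take $e(s)=1+s$. For $\ell\geq1$ let $e$ be the polynomial of degree less than $2\ell$ which interpolates $\sqrt s$ and its derivative at $c_1^2,\dots,c_\ell^2$. The derivative of $\sqrt s$ of order $2\ell$ is negative. By the remainder formula for Hermite interpolation, $e(s)-\sqrt s$ is therefore $\prod(s-c_j^2)^2$ times a positive, locally bounded below factor for $s\geq0$. This gives \eqref{weight}.

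Define
\begin{gather}\label{Theta}
\Theta(z)=q(\zeta)\sqrt{P(z)}\,\prod_{j=1}^\ell(z-\mu_j),\qquad\text{where}\quad\int_{E_j^-}^{E_j^+}\Theta(\la)\,d\la=0,\quad 1\leq j\leq\ell.
\end{gather}
For a closed gap the condition is replaced by $\mu_j=E_j^\pm$. These are $\ell$ linear conditions on a monic polynomial of degree $\ell$, and each of them forces a zero in $[E_j^-,E_j^+]$. So the homogeneous system has only the trivial solution, the polynomial exists, and $\mu_j\in[E_j^-,E_j^+]$. The boundary values of $\Theta$ from $\C_+$ have the following signs:
\begin{gather}\label{signs}
\Theta=\I|\Theta|\ \ \text{on}\ \Sigma,\qquad
\Theta>0\ \ \text{on}\ (E_0,\infty),\ (E_j^-,\mu_j),\qquad
\Theta<0\ \ \text{on}\ (-\infty,-2),\ (\mu_j,E_j^+).
\end{gather}
Moreover, $\Theta=wS+o(1)$ on $\Gamma_\sigma$.

\section{Comparison of the solution with the model}\label{sec4}

In this section we assume that $b(t)\leq B$ on an interval $[0,\tau]$, and all times are taken from it. Set
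\[
f=F-\hat F,\qquad \delta=N-N_+,\qquad \|\delta\|_s=\max_{z\in\Gamma_s}|\delta(z,t)|.
\]
The function $\delta$ is holomorphic outside $\Gamma_{\sigma/4}$, and
\begin{gather}\label{deltaeq}
\dot\delta=-N_+\delta-\tfrac12\delta^2-2f,\qquad \delta=-2f/z+O\big(z^{-2}\big)\quad\text{as}\quad z\to\infty.
\end{gather}
In particular, $|f|\leq C\|\delta\|_\sigma$. We have $|\im(N+S)|\geq|\im z|$, and $|N+S|\geq R/2$ for $|\re\zeta|\geq R/2$. Hence, on and outside $\Gamma_{\sigma/2}$,
\begin{gather}\label{basic}
|\delta|\leq C,\qquad |2S+\delta|\geq c.
\end{gather}
Likewise $|N-N_-|=|D+\delta|\geq c$ near $\Gamma_\sigma$. Our Lyapunov functional is
\begin{gather}\label{Ldef}
\mathcal L(t)=-\frac1{2\pi\I}\oint_{\Gamma_\sigma}\Theta(z)L(z,t)\,dz,\qquad
L(z,t)=-2\int_0^t\frac{f(s)}{N(z,s)-N_-(z,s)}\,ds.
\end{gather}
We study it in two steps.

\medskip
\emph{Step 1}. We first interpret $L$ as the logarithm of $\psi$ conjugated by the $g$-function. By \eqref{riccati},
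\[
\frac{d}{dt}\log(N-N_-)=-\frac12(N+N_-)-\frac{2f}{N-N_-}.
\]
Let $t\in T\N$ and write $\nu(z)=N_-(z,0)$. Then for $z\in\mathcal E\cap\C_+$,
\begin{gather}\label{conj}
L(z,t)=\log\psi(z,t)-tg(z)+\log\big(N(z,t)-\nu(z)\big)-\log\big(N(z,0)-\nu(z)\big).
\end{gather}
Here $\log\psi=\frac12\int_0^tN\,ds$ has positive imaginary part. The last two logarithms have imaginary parts in $(0,\pi)$.

It is essential that the constant in the next lemma depends neither on $t$ nor on $B$.

\begin{Lemma}\label{lower}
For $t\in T\N\cap[0,\tau]$ we have $\mathcal L(t)\geq-C_0$.
\end{Lemma}

\begin{proof}
The time derivative of $\log\big(\psi\,(N+\I)\big)$ equals $(\frac\I2N+2V)/(N+\I)$, which is bounded in $\mathcal E\cap\C_+$. So for fixed $t$ the function $\im L$ is bounded there. Consequently $L(\cdot+\I y,t)$ converges in $L^2_{\rm loc}$ as $y\downarrow0$, and we can collapse the contour onto the real line. Using $L(\bar z,t)=\overline{L(z,t)}$ and \eqref{signs}, we obtain
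\begin{gather}\label{real}
\pi\mathcal L(t)=\int_\Sigma|\Theta|\re L\,d\la+\int_{I\setminus\Sigma}\Theta\im L\,d\la.
\end{gather}
Here $I$ is the real interval enclosed by $\Gamma_\sigma$, and all boundary values are taken from $\C_+$. We estimate the parts of \eqref{real} separately.

\emph{The outer intervals.} Fix $\la_0\geq7$, depending only on $K$, such that $\la_0>\|J(0)\|$ and $\pm N(\la,0)>0$ for $\pm\la\geq\la_0$. For such $\la\in I$ also $\pm\nu(\la)<0$. Thus $\arg(N(\la,0)-\nu)$ equals $0$ for $\la\geq\la_0$ and $\pi$ for $\la\leq-\la_0$. By \eqref{conj} and Lemma~\ref{floquet}$(c)$, $\im L\geq-\pi$ on $(E_0,\la_0)$ and $\im L\geq0$ to the right of $\la_0$. The right interval therefore contributes at least $-C_0$.

For $\la\leq-\la_0$ the function $N(\la,s)$ is real for all $s$. So $\arg\psi=0$ and $\im L\leq0$ there. By the linear equation, $\psi(z,t)$ is an affine function of $N(z,0)$ with real entire coefficients. On $(-\infty,-2)$ it is thus real and meromorphic, with at most simple poles at the eigenvalues of $J(0)$. As $\la$ increases, $\arg\psi$ grows by $\pi$ at a pole and drops at a zero. Hence
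\[
\im L(\la,t)\leq\pi+\pi\,\#\{i\colon\la_i<\la\},\qquad-\la_0<\la<-2.
\]
Since $-C_0|\la+2|^{1/2}\leq\Theta\leq0$ on this interval, \eqref{ks} shows that the left interval contributes at least $-C_0$.

\emph{A factorization in $Q_+$.} Let $z\in Q_+$. Let $\chi\not\equiv0$ solve $\ddot\chi=V\chi$ on $[0,t]$, with the actual force $F$, and assume $\im(\bar\chi\dot\chi)\leq0$ at time $t$. By \eqref{mono}, $\im(\bar\chi\dot\chi)<0$ at time $0$. In particular, $\chi(z,0)\neq0$. Constancy of the Wronskian gives
\begin{gather}\label{wronskian}
2\big(\chi\dot\psi-\dot\chi\psi\big)(z,t)=\chi(z,0)H(z),\qquad
H(z)=N(z,0)-\frac{2\dot\chi(z,0)}{\chi(z,0)},\qquad\im H\geq\im z.
\end{gather}

\emph{The gaps.} Take $\chi=0$ and $2\dot\chi=-1$ at time $t$. Then $\psi(z,t)=\chi(z,0)H(z)$, where $\chi(z,0)$ is a real entire function without zeros in $Q_+$. The boundary value $\vartheta(\la)$ of its argument is a nonincreasing step function. By \eqref{conj} and Lemma~\ref{floquet}$(c)$, on each gap $\im L$ differs from $\vartheta$ by a constant and a term of modulus at most $2\pi$. The normalization \eqref{Theta} removes the constant. Together with \eqref{signs} it also gives
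\[
\int_{E_j^-}^{E_j^+}\Theta\,\vartheta\,d\la=\int_{E_j^-}^{E_j^+}\Theta(\la)\big(\vartheta(\la)-\vartheta(\mu_j+0)\big)\,d\la\geq0.
\]
So each gap contributes at least $-C_0$, however many eigenvalues it contains.

\emph{The bands.} We use the following consequence of the Poisson representation. Let $U\geq0$ be harmonic in $\C_+$ or in $Q_+$. Then the integral of its boundary values over a fixed compact real segment, away from the corner, is at most a constant times the value of $U$ at a fixed interior point.

On $\Sigma$ we have $\re g=0$ and $|\nu|=|N_+(\cdot,0)|$, so
\[
\re L=\log|\mathcal A|-\log|N(\la,0)-\nu|,\qquad \mathcal A=\psi(\la,t)\big(N(\la,t)-\nu\big).
\]
Taking $U=\log|N(\cdot,0)+\I|$ and $U=\log|N_+(\cdot,0)+\I|$, we get $\int_\Sigma\log^+|N(\la,0)-\nu|\,d\la\leq C_0$. It remains to bound $\log|\mathcal A|$ from below. Note that $|\Theta|\leq C_0$ on $\Sigma$, and that $\log^-|\im\nu|$ is controlled by Lemma~\ref{floquet}$(d)$.

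Let first $-2<\la\leq v+2\eta$. For real $\la$, \eqref{mono} shows that $|\psi|^2\im N$ does not depend on time. Hence a.e.
\[
|\mathcal A|^2\geq4|\psi(\la,t)|^2\im N(\la,t)\,|\im\nu|=4\im N(\la,0)\,|\im\nu|.
\]
Since $v+2\eta<2$, we have $|\Theta|\leq C_0\sqrt{4-\la^2}$ on this interval, and \eqref{ks} gives the required bound.

Let now $\la\in\Sigma$, $\la\geq v+2\eta$. Apply \eqref{wronskian} with $\chi=1$ and $2\dot\chi=\nu(z)$ at time $t$. Then $\mathcal A=\chi(\la,0)H$. On the real line, \eqref{mono} gives $|\chi(\la,0)|^2\im\big({-2}\dot\chi/\chi\big)(\la,0)=|\im\nu|$, so $|\chi(\la,0)|^2\geq|\im\nu|/\im H$. Therefore a.e.
\[
|\mathcal A|^2\geq\frac{|\im\nu|}{U(\la)},\qquad U=\im\Big({-\frac1H}\Big).
\]
The function $U$ is harmonic in $Q_+$, and $0<U(z)\leq1/\im z$. So the integral of $\log^+U\leq U$ over this part of $\Sigma$ is at most $C_0$. This completes the estimate of \eqref{real}.
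\end{proof}

\emph{Step 2}. Next we differentiate $\mathcal L$. The term linear in the error drops out because $\Theta$ has the same branch points as $g$.

\begin{Lemma}\label{flux}
There is a function $\Lambda(t)$ with $|\Lambda(t)|\leq C\|\delta\|_\sigma^2$ and $|\Lambda(0)|\leq C_0$ such that, uniformly on $[0,\tau]$,
\begin{gather}\label{dissip}
\frac{d}{dt}(\mathcal L-\Lambda)=-f^2+o(1)\,\|\delta\|_\sigma^2.
\end{gather}
\end{Lemma}

\begin{proof}
By Lemma~\ref{floquet}$(e)$, $\oint_{\Gamma_\sigma}\Theta D^{-1}dz=0$. Hence
\[
\dot{\mathcal L}=\frac{f}{\pi\I}\oint_{\Gamma_\sigma}\Theta\Big(\frac1{D+\delta}-\frac1D\Big)dz
=\frac{f}{\pi\I}\oint_{\Gamma_\sigma}wS\Big(\frac1{2S+\delta}-\frac1{2S}\Big)dz+o(1)\,\|\delta\|_\sigma^2.
\]
By \eqref{basic}, the last integrand is holomorphic outside $\Gamma_\sigma$. We split $w=e(\zeta^2)-\zeta$. The odd part is evaluated by the residue at infinity, using \eqref{deltaeq}:
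\[
\frac{f}{2\pi\I}\oint\frac{\zeta\,\delta}{2S+\delta}\,d\zeta=-f^2.
\]
The even part equals
\begin{gather}\label{even}
\frac f{\pi\I}\oint\frac{e(\zeta^2)S}{2S+\delta}\,d\zeta,
\end{gather}
and we show that it is a time derivative up to a small error.

Move the contour to a circle $|\zeta|=R_1$, with $R_1$ so large that $\delta/S$ is small on and outside it. Regard $\delta$ as a function of $\zeta$ and put $\delta^*(\zeta)=\delta(-\zeta)$. Define
\[
X=\log\frac{(2S+\delta)(2S-\delta^*)}{2S\,(2S+\delta-\delta^*)},\qquad
\Lambda=-\frac1{4\pi\I}\oint_{|\zeta|=R_1}e\big(\zeta^2\big)S\,X\,d\zeta.
\]
As a function of $(\delta,\delta^*)$, $X$ vanishes to second order at the origin. Thus $|\Lambda|\leq C\|\delta\|_\sigma^2$. Since $S$ is odd in $\zeta$, equations \eqref{deltaeq} and \eqref{modelest} give
\[
\dot\delta=-S\delta-\tfrac12\delta^2-2f+O(\eps)\delta,\qquad
\dot\delta^*=S\delta^*-\tfrac12\delta^{*2}-2f+O(\eps)\delta^*.
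\]
The $O(\eps)$ terms contribute $O(\eps)\|\delta\|_\sigma^2$ to $\dot X$. Without them, the logarithmic time derivatives of $2S+\delta$, $2S-\delta^*$ and $2S+\delta-\delta^*$ are
\[
-\frac\delta2-\frac{2f}{2S+\delta},\qquad-\frac{\delta^*}2+\frac{2f}{2S-\delta^*},\qquad-\frac{\delta+\delta^*}2,
\]
respectively. Therefore
\[
\dot X=-2f\Big(\frac1{2S+\delta}-\frac1{2S-\delta^*}\Big)+O(\eps)\|\delta\|_\sigma^2.
\]
The substitution $\zeta\mapsto-\zeta$ shows that the integrals of $e(\zeta^2)S/(2S-\delta^*)$ and $e(\zeta^2)S/(2S+\delta)$ are opposite. So $\dot\Lambda$ equals \eqref{even} up to $O(\eps)\|\delta\|_\sigma^2$, which proves \eqref{dissip}.

Finally, $\Lambda(0)$ is a residue at infinity. It is a fixed polynomial in finitely many Laurent coefficients of $\delta(\cdot,0)=N(\cdot,0)-S+O(\eps)$. For small $\eps$ these coefficients are bounded in terms of $K$.
\end{proof}

\section{Estimate of the error and proof of the main result}\label{sec5}

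To absorb the last term in \eqref{dissip}, we have to control $\delta$ by the error $f$ in the force alone. Equation \eqref{deltaeq} is stable forward in time where $\re g>0$, and backward in time where $\re g<0$. The contour has to cross the level line $\re g=0$, and there we use analyticity.

\begin{Lemma}\label{observe}
If $b\leq B$ on $[0,\tau]$, then
\begin{gather}\label{obs}
\int_0^\tau\|\delta\|_\sigma^2\,dt\leq C\Big(1+\int_0^\tau f^2\,dt\Big),
\end{gather}
with $C$ independent of $\tau$.
\end{Lemma}

\begin{proof}
Let $\|\cdot\|_{L^2}$ denote the norm of $L^2(0,\tau)$, and put
\[
Y=1+\|f\|_{L^2}+\big\|\,\|\delta\|_{7\sigma/8}^2\,\big\|_{L^2}.
\]
Let $\mathcal R$ be the ring between $\Gamma_{7\sigma/8}$ and $\Gamma_{2\sigma}$. For $z\in\mathcal R$ we have $\int_s^tN_+=2(t-s)g+O(1)$ and $|g|\leq C$. Regard \eqref{deltaeq} as a linear equation with source $-2f-\frac12\delta^2$. Integrate it from $t=0$ if $\re g>0$, and from $t=\tau$ if $\re g<0$. Young's inequality and \eqref{basic} give
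\begin{gather}\label{dichotomy}
|\re g(z)|\;\|\delta(z,\cdot)\|_{L^2}\leq CY,\qquad z\in\mathcal R.
\end{gather}

In $\mathcal R$ we have $g=S/2+O(\eps)$ and $S'\neq0$. So there is $r>0$, independent of $\eps$, such that $g$ maps a neighborhood in $\mathcal R$ of any point $z_0\in\Gamma_{15\sigma/16}$ conformally onto the disc $|g-g(z_0)|<4r$. We claim that $\|\delta(z_0,\cdot)\|_{L^2}\leq CY$. If $|\re g(z_0)|\geq r$, this is \eqref{dichotomy}. Otherwise put $g_0=\I\im g(z_0)$. On the circle $|g-g_0|=2r$ we have
\[
\big|(g-g_0)^2+4r^2\big|=4r|\re g|.
\]
By \eqref{dichotomy}, the $L^2$-valued holomorphic function $\big((g-g_0)^2+4r^2\big)\delta$ is bounded by $CY$ on this circle, and hence inside it. At $z_0$ the scalar factor is at least $4r^2$, which proves the claim.

Cauchy's formula on $\Gamma_{15\sigma/16}$ now gives $\big\|\,\|\delta\|_\sigma\big\|_{L^2}\leq CY$. By Hadamard's three circles theorem in the Joukowski variable, and by \eqref{basic},
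\[
\|\delta\|_{7\sigma/8}\leq\|\delta\|_\sigma^{3/4}\|\delta\|_{\sigma/2}^{1/4}\leq C\|\delta\|_\sigma^{3/4}.
\]
Thus
\begin{gather}\label{cubic}
\int_0^\tau\|\delta\|_\sigma^2\,dt\leq C\Big(1+\int_0^\tau f^2\,dt+\int_0^\tau\|\delta\|_\sigma^3\,dt\Big).
\end{gather}

It remains to remove the cubic term. Fix a closed disc far to the right of $\mathcal E$ on which $\re(N+N_+)\geq2$, and let $u(t)$ be the maximum of $|\delta|$ on it. From $\dot\delta=-\frac12(N+N_+)\delta-2f$ we get
\[
u(t)\leq C\E^{-t}+2\int_0^t\E^{-(t-s)}|f(s)|\,ds,\qquad\text{so}\qquad\|u\|_{L^2}\leq C\big(1+\|f\|_{L^2}\big).
\]
The functions $\delta(\cdot,t)$ are uniformly bounded outside $\Gamma_{\sigma/2}$. By Montel's theorem and the identity theorem, for every $\kappa>0$ there is $\kappa'>0$ such that $\|\delta\|_\sigma\geq\kappa$ implies $u\geq\kappa'$. Hence $\|\delta\|_\sigma^3\leq\kappa\|\delta\|_\sigma^2+C_\kappa u^2$. Inserting this into \eqref{cubic} with a small $\kappa$ gives \eqref{obs}.
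\end{proof}

We now combine the three lemmas. Let $b\leq B$ on $[0,t]$, where $t\in T\N$. Integrate \eqref{dissip} and use $\mathcal L(0)=0$, Lemma~\ref{lower} and Lemma~\ref{observe}. This gives
\[
\int_0^tf^2\,ds\leq C_0+|\Lambda(t)|+o(1)\Big(1+\int_0^tf^2\,ds\Big).
\]
Fix this value of $C_0$. For small $\eps$ we conclude that
\begin{gather}\label{key}
\int_0^tf^2\,ds\leq2C_0+1+2|\Lambda(t)|.
\end{gather}
The next step removes the assumption on $b$.

\begin{Theorem}\label{bounded}
There exist $B$ and $\eps_0>0$, depending only on $v$, $\gamma$, $K$, such that for $\eps\leq\eps_0$
\begin{gather}\label{global}
\sup_{t\geq0}b(t)\leq B,\qquad\int_0^\infty\|\delta\|_\sigma^2\,dt<\infty.
\end{gather}
\end{Theorem}

\begin{proof}
By Lemma~\ref{apriori} there is $C_1$ such that $b(0)\leq C_1$ and such that $\int_0^tf^2\,ds\leq2C_0+3$ implies $b(t)\leq C_1$. Since $C_0$ does not depend on $B$, we may set $B=C_1+1$.

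Suppose that $b\leq B$ on $[0,\tau]$. Then $|\Lambda|\leq C$ and $|f|\leq C$. By \eqref{key} and \eqref{obs},
\begin{gather}\label{finite}
\int_0^\tau\|\delta\|_\sigma^2\,dt\leq C.
\end{gather}
By \eqref{deltaeq}, $\|\delta\|_\sigma$ is Lipschitz in $t$ with constant $C$. Moreover, $|\Lambda(t)|>1$ implies $\|\delta\|_\sigma\geq c$. So the number of $t\in T\N\cap[0,\tau]$ with $|\Lambda(t)|>1$ is bounded by an integer $n_*$ which is independent of $\tau$ and $\eps$.

Hence there is a time $t_0\in[0,\tau]$ with $\tau-t_0\leq(n_*+1)T$ such that either $t_0=0$, or $t_0\in T\N$ and $|\Lambda(t_0)|\leq1$. In both cases $b(t_0)\leq C_1$, by \eqref{key} and the choice of $C_1$. Lemma~\ref{apriori} now gives
\[
b(\tau)\leq C_1+\eps(n_*+1)T<B
\]
for small $\eps$. By continuity, $b$ never reaches $B$. Then \eqref{finite} holds for every $\tau$.
\end{proof}

It remains to translate \eqref{global} into Theorem~\ref{main}. Since $\|\delta\|_\sigma$ is Lipschitz and square integrable, it tends to $0$. In particular, $N(z,t+iT)\to N_+(z,t)$ outside $\Gamma_\sigma$ as the integer $i$ tends to infinity. The spectral measures of $J(t)$ are supported in a fixed interval, so
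\[
N_+(z,t)=z-p_0(t)-2\hat F(t)\int\frac{d\hat\rho_t(\la)}{z-\la}
\]
for a compactly supported probability measure $\hat\rho_t$. This measure is periodic and weakly continuous in $t$. By Lemma~\ref{floquet} and \eqref{T12}, $N_+(\cdot,t)$ is real and meromorphic on $\R\setminus\Sigma$, and it has positive imaginary part a.e.\ on $\Sigma$. Hence $\hat\rho_t$ has infinite support, and its Jacobi matrix $\hat J(t)$ has the spectral properties stated in the theorem. Denote the entries of $\hat J$ by $\hat p_n$, $\hat a_n$, and put $\hat a_0=\hat F^{1/2}$.

Each entry of a Jacobi matrix is a smooth function of finitely many moments of its spectral measure, as long as the corresponding Hankel determinants are positive. On the compact family $\{\hat\rho_t\}$ these determinants are bounded away from zero. The moments are read off from the Laurent coefficients of $N$. Therefore, for each $n$ and all large $t$,
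\begin{gather}\label{entries}
|a_n(t)-\hat a_n(t)|+|p_n(t)-\hat p_n(t)|\leq C(n)\,\|\delta\|_\sigma.
\end{gather}
Passing to the limit along $t+iT$ in the integrated form of \eqref{flaschka}, we see that $\hat a_n$, $\hat p_n$ solve \eqref{flaschka} with the same $p_0$. So
\[
\hat x_n(t)=x_0(t)-2\sum_{i=0}^{n-1}\log\hat a_i(t)
\]
solves \eqref{toda}, \eqref{driver}, and $\hat x_n(t)-vt$ is $T$-periodic. It is determined by $N_+$ and hence does not depend on the initial data. Finally, \eqref{entries} and \eqref{global} give \eqref{conv} and \eqref{l2}. Theorem~\ref{main} is proved.

\end{document}
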